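\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{cnj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[Sublinearly reinforced walk in the plane]
{Sublinearly Reinforced Walk in the Plane:\\ Recurrence and Growth of the Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For edge-reinforced random walk on $\Z^2$ with the sublinear weights $a+k^\alpha$, where $\alpha<1$ is near one and $a>0$ is small, we prove almost sure recurrence. We also show that the inner and outer radii of the range both grow with exponent $(1-\alpha)/(3-2\alpha)$.
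\end{abstract}

\maketitle

\section{Introduction.}

A reinforced random walk builds the domain in which it moves, and its recurrence depends on whether it remains confined by that domain. Given a non-decreasing $w:\{0,1,\ldots\}\to(0,\infty)$, the edge-reinforced random walk (\textsc{errw}) $\{Y_m\}$ on $\Z^d$ starts at the origin. At each step it crosses an adjacent edge with probability proportional to $w(k)$, where $k$ counts the earlier crossings of that edge in either direction. If $\sum_k 1/w(k)<\infty$, the walk is eventually trapped on one edge (see \cite{Da,Se,LT}). Otherwise it is recurrent when $d=1$, by \cite{Da}.

For $d\ge2$ the theory is well developed only for the linear weights $w(k)=a+k$. That walk is recurrent in every dimension when $a$ is small \cite{ACK,ST}, and on $\Z^2$ for every $a$ (see \cite{SZ}, which builds on \cite{MR}). All these proofs rely on the linearly reinforced walk being a mixture of Markov chains. At the other extreme is the once-reinforced walk, whose recurrence on $\Z^2$ is an open question of Keane. Beffara and Sidoravicius conjectured that under strong reinforcement it stays within a slowly inflating ball of visited sites (see \cite[Section 2]{Ko}). It is known to be transient for weak reinforcement and $d\ge6$ \cite{EK}, to obey the predicted lower bound on the size of the range \cite{BP}, and to be recurrent on $\Z$ times a finite graph under strong reinforcement \cite{KSS}. As far as we know, recurrence on $\Z^2$ has not been proved for any non-linear $w$.

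Dembo, Huang and Sidoravicius \cite{DHS} studied the simpler situation in which the growth is prescribed. For walks on suitably regular domains of radius $f(t)$ in $\Z^d$, $d \ge 3$, they showed that recurrence is decided by the divergence of $J_f=\int^\infty f(t)^{-d}dt$. Their conjecture that simple random walk on increasing subgraphs of a recurrent graph is recurrent was recently proved by Li and Park \cite{LP}, for general increasing conductances. Such results do not carry over to conductances that depend on the walk, which can make it transient on $\Z^2$ even while increasing within $[1,2]$ (see \cite[Theorem 6.1]{ABGK}). An inflating ball has been established in \cite{BNPS} for the centrally excited walk, where a drift towards the origin is part of the rule.

Here we prove recurrence, and find the rate of growth, for reinforced walks with the following weights.

\begin{assumption}\label{ass}
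The function $w$ is non-decreasing, $w(0)=a\in(0,1]$, and $k^\alpha\le w(k)\le k^\alpha+1$ for all $k\ge1$.
\end{assumption}

\noindent
The main examples are $w(k)=a+k^\alpha$ and $w(k)=(a^{1/\alpha}+k)^\alpha$. Small $a$ means strong reinforcement.

\begin{thm}\label{recthm}
There exists $\alpha_0<1$ such that for every $\alpha\in[\alpha_0,1)$ and some $a_0(\alpha)>0$, the following holds. If $w$ satisfies Assumption \ref{ass} with $a\le a_0$, then the \textsc{errw} on $\Z^2$ a.s. visits every site infinitely often.
\end{thm}

We write $|x|$ for the supremum norm and $B(x,r):=\{y\in\Z^2:|y-x|\le r\}$.

\begin{thm}\label{growthm}
In the setting of Theorem \ref{recthm}, let $\nu:=(1-\alpha)/(3-2\alpha)$. Almost surely, for every $\ep>0$ and all large $m$,
\[
B(0,m^{\nu-\ep})\subseteq\{Y_0,\ldots,Y_m\}\subseteq B(0,m^{\nu+\ep}).
\]
Further, a.s. the number of visits to the origin by step $m$ is $m^{1-2\nu+o(1)}$.
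\end{thm}

\begin{remark}
The number of visits agrees with $\int^m f(t)^{-2}dt$ for $f(t)=t^\nu$, as the criterion of \cite{DHS} suggests. In particular, the walk spends a vanishing fraction of its time at the origin. The linearly reinforced walk with small $a$ is instead a mixture of positive recurrent chains \cite{ACK,ST}. So, however close $\alpha$ is to one, the long-time behavior differs from that of the linear walk.
\end{remark}

We expect the same picture for all exponents and dimensions. The case $\alpha=0$ of the next statement is the known prediction for the once-reinforced walk.

\begin{cnj}\label{cj}
Let $d\ge2$, $\alpha\in[0,1)$, $w(0)=a$ and $w(k)=a+k^\alpha$ for $k\ge1$. For small $a$, the \textsc{errw} on $\Z^d$ is recurrent, and both radii of its range grow with exponent $(1-\alpha)/(d+1-d\alpha)$.
\end{cnj}

\begin{remark}
Our theorems confirm only part of Conjecture \ref{cj}, and they do not settle Keane's question. The proof loses fixed powers of the local time, which must be paid for by its power $\alpha/(1-\alpha)$. We have not optimized these losses, and our explicit $\alpha_0$ is extremely close to one. The restriction to $d=2$ enters in Steps IV and V of Section \ref{sec3}.
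\end{remark}

The proof works in continuous time, where the conductance at a site of local time $\ell$ is about $\ell^\gamma$, for $\gamma=\alpha/(1-\alpha)$. Over a short period, the increment of the local time is a non-negative, nearly harmonic function. Our main observation, Lemma \ref{decay}, is that the walk therefore cannot spend time at a site without reinforcing the edges that carry the electrical current from that site to the boundary of a surrounding box. This holds whatever the walk does outside the box, and it keeps the effective resistance below $\ell^{5-\gamma}$. In the plane, this bound forces each well-visited site to be joined by strong edges to a site of larger local time. We propagate the latter property from scale to scale, and show that it survives sparse defects. Since such an ascent can end only at the origin, the origin is visited often.

The continuous-time embedding goes back to Rubin (see \cite{Da,Se}), and is used in a similar form in \cite{ST}. At the initial scale we follow the path of first entrances, an idea from \cite{ACK}. Beyond these, we use only textbook facts about electrical networks and random walks.

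We prove Theorem \ref{recthm} in Section \ref{sec2}, deferring the deterministic passage between scales to Section \ref{sec3}. Theorem \ref{growthm} is proved in Section \ref{sec4}.

\section{Proof of Theorem \ref{recthm}}\label{sec2}

Throughout, we set
\[
\gamma:=\frac{\alpha}{1-\alpha},\qquad \kappa:=\frac{\gamma+1}{2},\qquad p:=3000,\qquad K:=100p,
\]
and define $\alpha_0$ so that $\alpha\ge\alpha_0$ means $\gamma\ge1000pK^2$. Constants $C$, and those implicit in $O(\cdot)$, depend only on $\alpha$. Every scale that we use is at least $a^{-1/3}$, so by decreasing $a_0$ we may take it as large as we wish in terms of $\alpha$. We use this without further comment to absorb constants and powers of logarithms.

Attach independent rate one Poisson processes $\Pi_{xy}$ to the oriented edges of $\Z^2$. We construct a continuous-time walk $X_t$, for which we use the following notation.
\begin{itemize}
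\item $N_t(x,y)$ is the number of jumps from $x$ to $y$ during $[0,t]$. For $e=xy$, put $N_t(e):=N_t(x,y)+N_t(y,x)$ and $N_t(x):=\sum_{e\ni x}N_t(e)$.
\item $c_t(e):=w(N_t(e))$ is the conductance of $e$, and $\pi_t(x):=\sum_{e\ni x}c_t(e)$.
\item $\lambda_t(e):=N_t(e)^{1-\alpha}$, so that $\lambda_t(e)^\gamma\le c_t(e)\le\lambda_t(e)^\gamma+1$.
\item $\ell_t(x)$ is the time spent at $x$ during $[0,t]$. We call it the \emph{level} of $x$.
\end{itemize}
At time $0$ the walk jumps from the origin to a uniformly chosen neighbor. Thereafter it jumps from $x$ to $y$ whenever $\Pi_{xy}\big(\kappa\int_0^tc_s(xy)\,d\ell_s(x)\big)$ increases. It thus crosses each adjacent edge $e$ at rate $\kappa c_t(e)$, so its jump chain is the \textsc{errw}. There is no explosion, since $\sum_k1/w(k)=\infty$. The \emph{parent} of a visited site $x\ne0$ is the site from which $x$ was first entered.

Let $Z_{xy}$ be the least $z\ge1$ such that $|\Pi_{xy}(v)-v|\le z(1+\Pi_{xy}(v))^{2/3}$ for all $v\ge0$. Chernoff's bound for the arrival times gives $\P(Z_{xy}>z)\le Ce^{-z/C}$. By construction, at all times,
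\begin{equation}\label{noise}
\Big|N_t(x,y)-\kappa\int_0^tc_s(xy)\,d\ell_s(x)\Big|\le2Z_{xy}\big(1+N_t(x,y)\big)^{2/3}.
\end{equation}

\begin{defn}
For an integer $n\ge a^{-3}$, the box $B(o,n)$ is \emph{quiet} if $Z_{xy}\le\log^2n$ for all $x\in B(o,10n)$ and $y\sim x$.
\end{defn}

A box fails to be quiet with probability at most $e^{-(\log n)^2/C}$. The next four lemmas are deterministic statements about a quiet box $B(o,n)$. In them we put $Z:=\log^2n$ and $\zeta:=a^{-1}\log^3n$.

\begin{lem}\label{levels}
The following hold at all times, for sites and edges in $B(o,9n)$.
\newline
(a). We have $(N(x)/4)^{1-\alpha}-CZ\le\ell(x)\le N(x)^{1-\alpha}+CZ$. Further, for any $H\ge\log^3n$,
\begin{equation}\label{pi}
\ell(x)\ge H\ \Rightarrow\ \pi(x)\ge\tfrac12H^\gamma,\qquad
\ell(x)\le H\ \Rightarrow\ \pi(x)\le5H^\gamma.
\end{equation}
(b). If $e=xy$, $s\le t$, $N_s(e)\ge1$ and $u:=\ell_t-\ell_s$, then
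\[
\lambda_t(e)-\lambda_s(e)=\tfrac12\big(u(x)+u(y)\big)+O\big(ZN_s(e)^{-1/4}\big).
\]
(c). We have $\frac12(\ell(x)+\ell(y))\le\lambda(xy)+\zeta$ for $y\sim x$, and $\frac14\sum_{y\sim x}\ell(y)\le\ell(x)+\zeta$.
\newline
(d). If $y\in B(o,3n)$, $1\le r\le2n$ and $|z-y|\le r$, then $\ell(z)\le C\log(2r)\,(\ell(y)+\zeta r^2)$.
\end{lem}

\begin{proof}
Consider on $[s,t]$ a counting process $N\ge1$ and a continuous non-decreasing function $A$ with $|A-N|\le CZN^{2/3}$. Let $W$ be non-decreasing, with $bk^\alpha\le W(k)\le bk^\alpha+4$ for some $b\in[1,4]$. We claim that
\begin{equation}\label{abel}
\frac1{\gamma+1}\int_s^t\frac{dA}{W(N)}=\frac{N_t^{1-\alpha}-N_s^{1-\alpha}}{b}+O\big(ZN_s^{-1/4}\big).
\end{equation}
Indeed, while $N=k$ the function $A$ increases by $1+\varepsilon_{k+1}-\varepsilon_k$, where $|\varepsilon_k|\le CZk^{2/3}$. The sum of $1/W(k)$ over $N_s\le k\le N_t$ gives the main term, up to $O(N_s^{1-2\alpha})$. By summation by parts, the terms $\varepsilon_{k+1}-\varepsilon_k$ with $j\le k<2j$ contribute $O(Zj^{2/3-\alpha})$. Summing over $j=2^iN_s$ yields \eqref{abel}, as $\alpha\ge11/12$.

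In view of \eqref{noise}, part (b) is \eqref{abel} for $N=N(e)$, $W=w$ and $A=\kappa\int c(e)\,(d\ell(x)+d\ell(y))$.

For part (a), take $N=N(x)$ and $A=2\kappa\int\pi(x)\,d\ell(x)$, starting from the first visit to $x$. These satisfy our hypothesis, because $N(x)$ is within one of twice the number of departures from $x$. Now $(\gamma+1)\ell(x)=\int dA/\pi(x)$, and by concavity
\[
N(x)^\alpha\le\pi(x)\le4(N(x)/4)^\alpha+4 .
\]
Applying \eqref{abel} with $b=1$ and with $b=4^{1-\alpha}$ gives the bounds on $\ell(x)$. Together with the last display, they imply \eqref{pi}.

Until $e=xy$ is crossed, \eqref{noise} gives $\ell(x)+\ell(y)\le CZ/a$. Hence by part (b), $\frac12(\ell(x)+\ell(y))\le\lambda(e)+CZ/a$ at all times. We average this over the four edges at $x$ and use $\frac14\sum_{e\ni x}\lambda(e)\le(N(x)/4)^{1-\alpha}\le\ell(x)+CZ$, which proves part (c).

Finally, run a simple random walk from $y$ until it hits $z$ or leaves $B(y,2r)$. This takes $O(r^2)$ steps on average, and the walk hits $z$ with probability at least $1/(C\log(2r))$ (see \cite[Section 1.6]{La}). By part (c), each step increases the mean of $\ell$ by at most $\zeta$, so optional stopping gives part (d).
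\end{proof}

Put $\Lambda:=B(o,n-1)$ and $\delta:=n^{-20}$, noting that at most $8n^2$ edges meet $\Lambda$. Let $\sigma$ be the first time at which some site of $B(o,n)$ has level $n^3$. By Lemma \ref{levels}(d),
\begin{equation}\label{sigma}
\ell_t(y)\le n\ \text{ for some }y\in B(o,n)\quad\Rightarrow\quad t\le\sigma .
\end{equation}
We call $[s,t]$ \emph{short} if $\ell_t-\ell_s\le\delta$ on $B(o,n)$. Cutting whenever some site has gained $\delta$, we can split any $n$ or fewer disjoint intervals in $[0,\sigma]$ into a total of at most $Cn^5/\delta$ short intervals.

Let $\cE_t(f,g):=\sum_ec_t(e)\nabla f(e)\nabla g(e)$, where $\nabla f(e)$ is the difference of $f$ along $e$ in a fixed orientation. The \emph{frozen walk} at time $t$ is the discrete-time Markov chain of transitions $P_t(x,y)=c_t(xy)/\pi_t(x)$.

\begin{lem}\label{short}
Suppose $[s,t]$ is short and let $u:=\ell_t-\ell_s$.
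\newline
(a). For each edge $e=xy$ that meets $\Lambda$, with $\eta(e):=\delta^2c_s(e)+\delta^{-10}$,
\[
c_s(e)-\frac{c_s(e)^2}{c_t(e)}\ge\frac\gamma2\,c_s(e)^{1-1/\gamma}\big(u(x)+u(y)\big)-\eta(e).
\]
(b). If $F$ vanishes off $\Lambda$, then
\[
|\cE_s(u,F)|\le\delta^2\sum_ec_s(e)|\nabla F(e)|+\delta^{-11}\|F\|_\infty .
\]
In particular, $|P_su(y)-u(y)|\le2\delta^2$ whenever $y\in\Lambda$ and $\pi_s(y)\ge\delta^{-13}$.
\end{lem}

\begin{proof}
Let $\bar u:=\frac12(u(x)+u(y))\le\delta$, and let $o(\cdot)$ refer to $n\to\infty$. If $N_s(e)\ge\delta^{-9}$, then $\lambda_s(e)\to\infty$, and $\lambda_t(e)-\lambda_s(e)=\bar u+o(\delta^2)$ by Lemma \ref{levels}(b). Taylor's formula then gives
\[
c_t(e)-c_s(e)=\gamma\,c_s(e)^{1-1/\gamma}\,\bar u+o(\delta^2c_s(e))=o(\delta c_s(e)),
\]
and in particular $N_t(e)\le2N_s(e)$. Part (a) follows for such edges, since $c_s-c_s^2/c_t=(c_t-c_s)-(c_t-c_s)^2/c_t$. If $N_s(e)<\delta^{-9}$, the right side in part (a) is negative. In this case $N_t(e)\le3\delta^{-9}$, as we see by applying the preceding argument from the time, if any, at which $N(e)$ reaches $\delta^{-9}$.

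Let $J(x,y)$ be the number of jumps from $x$ to $y$ during $(s,t]$, less the number from $y$ to $x$. By \eqref{noise}, in both of the above cases,
\[
\big|\kappa^{-1}J(x,y)-c_s(e)(u(x)-u(y))\big|\le\delta\,(c_t(e)-c_s(e))+CZ(1+N_t(e))^{2/3}\le\eta(e).
\]
Since $\sum_{e=xy}J(x,y)(F(x)-F(y))=F(X_s)-F(X_t)$, this proves the bound in part (b). Taking for $F$ the indicator of $y$ gives the last claim.
\end{proof}

\begin{lem}\label{frozen}
Suppose $t\le\sigma$, $H^\gamma\ge n^{1000}$, $\ell_t(x)\ge H^2$ and $B(x,D)\subseteq\Lambda$ for an integer $D$. With probability at least $1-\delta$, the frozen walk at time $t$, started at $x$, spends its first $D^2/\log^2n$ steps in $B(x,D)\cap\{\ell_t\ge H\}$.
\end{lem}

\begin{proof}
If $y\in\Lambda$ has $\ell_t(y)<H$, then $P_t^m(x,y)\le\pi_t(y)/\pi_t(x)\le10H^{-\gamma}$, by reversibility and \eqref{pi}. If $|y-x|=D+1$, then $\pi_t(y)\le5n^{3\gamma}$, and the Varopoulos--Carne bound (see \cite[Section 13.2]{LyP}) states that
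\[
P_t^m(x,y)\le2\sqrt{\pi_t(y)/\pi_t(x)}\;e^{-D^2/(2m)} .
\]
Now sum over such $y$ and over $m\le D^2/\log^2n$.
\end{proof}

We next recall some facts about networks from \cite[Chapter 2]{LyP}. For $\Gamma\supseteq\Lambda^c$, let $R_t(x,\Gamma)$ be the effective resistance between $x$ and $\Gamma$ for the conductances $c_t$, which is zero if $x\in\Gamma$. It is non-increasing in $t$. It exceeds $R_t(z,\Gamma)$ by at most the sum of $1/c_t(e)$ along any path from $x$ to $z$.

Let $h$ be the voltage of the unit current from $x$ to $\Gamma$, with $h=0$ on $\Gamma$. Then $h(x)=\cE_t(h,h)=R_t(x,\Gamma)$, and
\begin{equation}\label{green}
0\le h(y)\le\min\{R_t(x,\Gamma),R_t(y,\Gamma)\} .
\end{equation}
The frozen walk from $x$ makes on average $\pi_t(y)h(y)$ visits to $y$ before it hits $\Gamma$. We say that an edge \emph{straddles} $v$ if $v$ lies strictly between the values of $h$ at its ends. For all but finitely many $v\in(0,h(x))$, the currents $c_t|\nabla h|$ through the edges that straddle $v$ add up to one. In particular, no current exceeds one. Lastly,
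\begin{equation}\label{path}
\text{some path in $B(o,n)$ from $x$ to $\Gamma$ has all conductances}\ \ge\frac1{9n^2R_t(x,\Gamma)},
\end{equation}
for otherwise a cutset of total conductance below $1/R_t(x,\Gamma)$ would separate $x$ from $\Gamma$.

\begin{lem}\label{decay}
Suppose $[s,t]$ is short, $x\notin\Gamma\supseteq\Lambda^c$ and $R:=R_s(x,\Gamma)\le\delta^{13}$. Let $h$ be the corresponding voltage at time $s$, and let $q(v)$ be the maximum of $1$ and of $c_s(e)^{1/\gamma}$ over the edges that straddle $v$. Then
\[
R_t(x,\Gamma)\le R-\gamma\,\big(\ell_t(x)-\ell_s(x)\big)\int_0^R\frac{dv}{q(v)}+Cn^2\delta^2R .
\]
\end{lem}

\begin{proof}
Put $u:=\ell_t-\ell_s$ and
\[
S:=\sum_{e=yz}c_s(e)^{1-1/\gamma}\big(u(y)+u(z)\big)\nabla h(e)^2 .
\]
Applying Thomson's principle at time $t$ to the unit flow $c_s\nabla h$, and then Lemma \ref{short}(a), we get
\[
R-R_t(x,\Gamma)\ge\sum_e\Big(c_s(e)-\frac{c_s(e)^2}{c_t(e)}\Big)\nabla h(e)^2\ge\frac\gamma2S-2\delta^2R .
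\]
To bound $S$ from below, let $F:=\Psi(h)$, where $\Psi(0)=\Psi'(0)=0$ and $\Psi''=2/q$. By Taylor's formula, for $y\sim z$,
\[
F(z)-F(y)\le\Psi'(h(y))\,(h(z)-h(y))+c_s(yz)^{-1/\gamma}(h(z)-h(y))^2 .
\]
Multiply this by $u(y)c_s(yz)\ge0$ and sum over $y$ and $z$. The sum $\sum_zc_s(yz)(h(z)-h(y))$ equals $-1$ at $y=x$ and vanishes off $\Gamma\cup\{x\}$, while $\Psi'(h)=0$ on $\Gamma$. Therefore
\[
-\cE_s(u,F)\le-u(x)\Psi'(R)+S .
\]
Here $F$ vanishes off $\Lambda$, $\|F\|_\infty\le R^2$ and $c_s|\nabla F|\le2Rc_s|\nabla h|\le2R$. So $|\cE_s(u,F)|\le Cn^2\delta^2R$ by Lemma \ref{short}(b). Since $\Psi'(R)=2\int_0^Rdv/q(v)$, the lemma follows.
\end{proof}

The following is the property that passes from scale to scale.

\begin{defn}\label{regular}
For an integer $L$ and $n:=L^p$, the site $x$ is \emph{$L$-regular} if both of the following hold.
\newline
(R1) At the time of the first visit to $x$, some site of $B(x,n)$ has level at least $2L^2$.
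\newline
(R2) At the time when $x$ reaches level $L$, it is joined to a site of level at least $2L$ by a path in $B(x,n)$ whose conductances are all at least $L^\gamma n^{-3}$.
\end{defn}

\noindent
Each condition is vacuous if the relevant time is infinite. Once its conclusion holds, it continues to hold, because levels and conductances never decrease.

\begin{ppn}\label{step}
Let $L_0\ge a^{-1/3}$ and $L\in[L_0^K,L_0^{K^2}]$ be integers, with $n_0:=L_0^p$ and $n:=L^p$. Suppose that $B(o,n)$ is quiet, and that all but at most $n_0^3$ sites of $B(o,2n)$ are $L_0$-regular.
\newline
(a). If $t\le\sigma$ and $\ell_t(x)\ge L_0^K$, then $R_t(x,\Lambda^c\cup\{0\})\le\ell_t(x)^{5-\gamma}$.
\newline
(b). If $|o|>2n$, then $o$ is $L$-regular.
\newline
(c). If $o=0$, then the origin reaches level $L$, and does so before the walk leaves $B(0,n/2)$.
\end{ppn}

\medskip
\noindent\emph{Proof of Theorem \ref{recthm}.}
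Let $L_*:=\lceil a^{-1/3}\rceil$. For $L=L_*$ and for each integer $L\ge L_*^K$, we construct events $\cG_L(x)$ with three properties:
\begin{itemize}
\item $\cG_L(x)$ depends only on the processes $\Pi_{yz}$ with $y\in B(x,10L^p)$;
\item on $\cG_L(x)$ the site $x$ is $L$-regular, provided $|x|>2L^p$;
\item $\P(\cG_L(x)^c)\le L^{-3pK^2}$.
\end{itemize}
We do so for $L_*$ in \textsc{Step I} and for larger $L$ in \textsc{Step II}, then deduce recurrence in \textsc{Step III}.

\smallskip\noindent
{\bf Step I.} Let $L=L_*$, $n=L^p$ and $k:=4pK^2$. Call the oriented edge $(y,z)$ \emph{quick} if the first point of $\Pi_{yz}$ is below $2\kappa aL^2$. This has probability at most $C/L$. Let $\cG_L(x)$ be the event that $B(x,n)$ is quiet and no self-avoiding path of $k$ quick edges ends at $x$. It fails with probability at most $e^{-(\log n)^2/C}+(C/L)^k\le L^{-3pK^2}$.

Suppose $\cG_L(x)$ holds, $|x|>2n$ and $x$ is visited. Put $x_0:=x$ and let $x_{i+1}$ be the parent of $x_i$. For some $j<k$ the edge $(x_{j+1},x_j)$ is not quick. Its conductance was $a$ until the first visit to $x_j$, so at that time $\ell(x_{j+1})\ge2L^2$. This gives (R1).

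The edge $x_ix_{i+1}$ was crossed before any time was spent at $x_i$. Hence, by parts (b) and (a) of Lemma \ref{levels},
\[
\lambda(x_ix_{i+1})\ge\tfrac12\ell(x_i)-CZ,\qquad \ell(x_{i+1})\ge\tfrac12\lambda(x_ix_{i+1})-CZ .
\]
When $\ell(x)=L$, the path $x_0,\ldots,x_{j+1}$ thus has all conductances at least $(5^{-k}L)^\gamma\ge L^\gamma n^{-3}$. This gives (R2).

\smallskip\noindent
{\bf Step II.} For $L\ge L_*^K$, take $L_0:=L_*$ if $L\le L_*^{K^2}$ and $L_0:=\lfloor L^{1/K}\rfloor$ otherwise, with $n_0$ and $n$ as in Proposition \ref{step}. Let $\cG_L(x)$ be the event that $B(x,n)$ is quiet and $\cG_{L_0}(y)$ fails for at most $n_0^3/2$ sites $y\in B(x,2n)$. Only $O(n_0^2)$ sites have $|y|\le2n_0$, so Proposition \ref{step}(b) gives the required regularity.

Any set of more than $n_0^3/2$ sites contains $\lceil n_0/C\rceil$ sites at mutual distances above $20n_0$. The corresponding events $\cG_{L_0}(y)$ are independent, and by induction each fails with probability at most $L_0^{-3pK^2}\le n^{-3}$. Consequently,
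\begin{equation}\label{bad}
\P(\cG_L(x)^c)\le e^{-(\log n)^2/C}+(25n^2\cdot n^{-3})^{n_0/C}\le e^{-(\log L)^2/C} .
\end{equation}
This is at most $L^{-3pK^2}$, which closes the induction.

\smallskip\noindent
{\bf Step III.} By \eqref{bad} and Borel--Cantelli, a.s., for every $A$ and all large enough $L$ and $n$,
\begin{equation}\label{as}
\begin{gathered}
\text{every $x$ with $2L^p<|x|\le L^A$ is $L$-regular,}\\
\text{and every $B(x,n)$ with $|x|\le n^A$ is quiet.}
\end{gathered}
\end{equation}
So the hypotheses of Proposition \ref{step} hold with $o=0$, for all large $L_0$ and all $L\in[L_0^K,L_0^{K^2}]$. By its part (c), $\ell_t(0)\to\infty$. Lemma \ref{levels}(d) then gives $\ell_t(y)\to\infty$ for every $y$, and Lemma \ref{levels}(a) gives $N_t(y)\to\infty$. \qed

\section{Proof of Proposition \ref{step}}\label{sec3}

Our choice of parameters ensures that
\[
L\ge L_0^K=n_0^{100},\qquad L_0^\gamma\ge n^{1000}=\delta^{-50},\qquad\zeta\le L_0^4 .
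\]
Suppose $z\in B(o,n)$ has level at least $H\in[n_0,n^3]$. By Lemma \ref{levels}(d), all sites of $B(z,H^{1/3})$ then have level at least $H^{3/4}$. Using also Lemma \ref{levels}(c), we deduce that
\begin{equation}\label{spread}
\ell\ge H^{1/2}\ \text{ and }\ c\ge H^{\gamma/2}\quad\text{on the sites and edges of }B(z,H^{1/3}).
\end{equation}

Let $\cD=\{z_1,\ldots,z_M\}$, with $M\le n_0^3$, consist of the sites of $B(o,2n)\setminus\{0\}$ that are not $L_0$-regular. We list them in the order of their first visits, placing unvisited sites last. Put
\[
\Gamma_j:=\Lambda^c\cup\{0,z_1,\ldots,z_j\},\qquad\beta:=\gamma-4 .
\]

The proof has six steps. In \textsc{Step I} we bound the resistance to $\Gamma_M$, where all irregular sites are grounded. In \textsc{Steps II} and \textsc{III} we remove these grounds one at a time, which proves part (a). In \textsc{Step IV} we find a site of high level near each visited site. Parts (b) and (c) then follow in \textsc{Steps V} and \textsc{VI}.

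\smallskip\noindent
{\bf Step I.} We claim that for $t\le\sigma$,
\begin{equation}\label{res1}
\ell_t(x)\ge L_0\quad\Rightarrow\quad R_t(x,\Gamma_M)\le2n_0^6\,\ell_t(x)^{-\beta} .
\end{equation}
Split $[0,t]$ into at most $Cn^5/\delta$ short intervals $[t_i,t_{i+1}]$, and set $Q_i:=n_0^6(1+n^3\delta^2)^i\le2n_0^6$. We show by induction that at time $t_i$, every site of level at least $L_0$ has $R(x,\Gamma_M)\ell(x)^\beta\le Q_i$. This is vacuous for $i=0$. For the inductive step fix $x\notin\Gamma_M$, and put $R:=R_{t_i}(x,\Gamma_M)$, $\ell:=\ell_{t_i}(x)$ and $u:=\ell_{t_{i+1}}(x)-\ell\le\delta$.

Suppose first that $\ell\ge\frac32L_0$. If $R\ell^\beta\le Q_i/2$, the bound at time $t_{i+1}$ follows from the monotonicity of the resistance. Otherwise we apply Lemma \ref{decay}, noting that $R\le Q_iL_0^{-\beta}\le\delta^{13}$. An edge that straddles $v\in(0,R)$ has an end $y$ with $h(y)>v$, and then $R_{t_i}(y,\Gamma_M)>v$ by \eqref{green}. The induction hypothesis gives $\ell_{t_i}(y)\le(Q_i/v)^{1/\beta}$, where we used that the latter number is at least $L_0$. Thus $q(v)\le5^{1/\gamma}(Q_i/v)^{1/\beta}$ by \eqref{pi}, and
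\[
\gamma\int_0^R\frac{dv}{q(v)}\ge\gamma\,5^{-1/\gamma}\frac{\beta}{\beta+1}\Big(\frac R{Q_i}\Big)^{1/\beta}R
\ge\gamma\,5^{-1/\gamma}\,2^{-1/\beta}\frac{\beta}{\beta+1}\cdot\frac R\ell\ge\frac{\beta R}{\ell} .
\]
The last inequality holds because $\log5+\log2+1<3.4$ and $\gamma$ is large. Over $[t_i,t_{i+1}]$ the resistance is therefore multiplied by at most $\exp(-\beta u/\ell+Cn^2\delta^2)$, while $\ell^\beta$ is multiplied by at most $\exp(\beta u/\ell)$. This gives the bound $Q_{i+1}$.

Suppose next that $\ell<\frac32L_0$ and $\ell+u\ge L_0$. Since $x$ is $L_0$-regular, at time $t_{i+1}$ a path of resistance at most $9n_0^5L_0^{-\gamma}$ joins it to a site $z$ of level at least $2L_0$. Either $z\in\Gamma_M$ or the first case applies to $z$, so $R_{t_{i+1}}(z,\Gamma_M)\le Q_{i+1}(2L_0)^{-\beta}$. As $\ell+u\le1.6L_0$, we obtain
\[
R_{t_{i+1}}(x,\Gamma_M)(\ell+u)^\beta\le(0.8)^\beta Q_{i+1}+Cn_0^5\le Q_{i+1} .
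\]

\smallskip\noindent
{\bf Step II.} We next claim that for $0\le j\le M$ and $s\le t\le\sigma$, with $g:=\ell_t(x)-\ell_s(x)$,
\begin{equation}\label{heal}
R_s(x,\Gamma_j)\le\delta^{13}\ \text{ and }\ g\ge L_0^2\quad\Rightarrow\quad R_t(x,\Gamma_j)\le n_0^{10}g^{-\beta} .
\end{equation}
Suppose the conclusion fails, so that $x\in\Lambda$ and $g\le n^3$. Fix a time in $[s,t]$. Let $R>n_0^{10}g^{-\beta}$ be the resistance from $x$ to $\Gamma_j$ at that time, and let $h$ be the corresponding voltage. The set $h(\Gamma_M)$ has at most $M+1\le2n_0^3$ elements. So with $\rho:=R/(16n_0^3)$, the points of $(0,R)$ at distance more than $2\rho$ from $h(\Gamma_M)$ have measure at least $R/2$.

Let $v$ be such a point and let $e$ straddle $v$. If $|\nabla h(e)|\ge\rho$, then $c(e)\le1/\rho$, since no current exceeds one. Otherwise, for an end $y$ of $e$, the function $f:=(\rho-|h-h(y)|)_+$ vanishes on $\Gamma_M$. A unit current crosses each value of $h$ in $(0,R)$, and $f$ varies only within a range of values of length $2\rho$. Hence $\cE(f,f)\le2\rho$, and by Dirichlet's principle
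\[
R(y,\Gamma_M)\ge f(y)^2/\cE(f,f)\ge\rho/2 .
\]
It follows from \eqref{res1} that $\ell(y)\le\max\{L_0,(4n_0^6/\rho)^{1/\beta}\}$. Since $4n_0^6/\rho\le64g^\beta/n_0$, in both cases $c(e)^{1/\gamma}\le g/\log^2n$.

Thus $\int_0^Rdv/q(v)\ge R\log^2n/(2g)$. Splitting $[s,t]$ into short intervals and applying Lemma \ref{decay} to each, we get
\[
R_t(x,\Gamma_j)\le\exp\big(-\tfrac\gamma2\log^2n+Cn^7\delta\big)\le n^{-3\gamma}\le g^{-\beta},
\]
which is a contradiction.

\smallskip\noindent
{\bf Step III.} Let $t\le\sigma$ and $x\in\Lambda$ be such that $\ell_t(x)\ge L_0^K=n_0^{100}$. Put $g:=n_0^{50}$ and let $s_j$ be the time at which $x$ reaches level $(M-j+1)g$. We show by downward induction on $j$ that
\begin{equation}\label{down}
R_{s_j}(x,\Gamma_j)\le n_0^{10}g^{-\beta} .
\end{equation}
For $j=M$ this follows from \eqref{res1}. Call an edge \emph{heavy} if its conductance is at least $\delta^{-14}$. To pass from $j$ to $j-1$, it suffices to find at time $s_j$ a path of heavy edges from $x$ to $\Gamma_{j-1}$. Indeed, then $R_{s_j}(x,\Gamma_{j-1})\le8n^2\delta^{14}\le\delta^{13}$, and \eqref{heal} applies on $[s_j,s_{j-1}]$.

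By \eqref{path} and \eqref{down}, some path from $x$ to $\Gamma_j$ has all conductances above $5g^{\gamma/2}$, and so is heavy. We may assume that it ends at $z_j\notin\Gamma_{j-1}$. Then $\ell_{s_j}(z_j)\ge g^{1/2}$ by \eqref{pi}, so all edges of $B(z_j,n_0^8)$ are heavy by \eqref{spread}. If this box contains the origin, we are done.

Otherwise, follow the parents of $z_j$ for $M+1$ generations. One of these ancestors is $L_0$-regular, and its first visit, at a time $s$, preceded that of $z_j$. By (R1), some $y\in B(z_j,n_0^8)$ has $\ell_s(y)\ge2L_0^2$. By \eqref{res1} and \eqref{path}, at time $s$ a heavy path joins $y$ to $\Gamma_M$. All sites on this path were visited by time $s$, so it ends in $\Gamma_{j-1}$. We join the two paths within $B(z_j,n_0^8)$, which completes the induction.

Since $(M+1)g\le\ell_t(x)/2$, one more application of \eqref{heal}, on $[s_0,t]$, yields
\[
R_t(x,\Gamma_0)\le n_0^{10}(\ell_t(x)/2)^{-\beta}\le\ell_t(x)^{5-\gamma} .
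\]
This proves part (a).

\smallskip\noindent
{\bf Step IV.} Put $D:=L^{18}$. Suppose that $z\in B(o,n/2)$, with $|z|\ge n/4$, is visited by time $t\le\sigma$. We claim that
\begin{equation}\label{high}
\ell_t(y)\ge L^3\quad\text{for some }y\in B:=B(z,2D).
\end{equation}
Assume the contrary. For $0\le j\le D/(3n_0)$, let $\tau_j\le t$ be the time at which the walk enters $B(z,D-3jn_0)$. For at least $D/(4n_0)$ values of $j\ge1$, the site $X_{\tau_j}$ is $L_0$-regular. For each of them, (R1) provides a site $x_j\in B(z,D)$ that is unvisited at time $\tau_{j-1}$ and has level at least $2L_0^2$ at time $\tau_j$. The level of $x_j$ thus rises from $L_0^2$ to $2L_0^2$ during an interval $I_j\subseteq[\tau_{j-1},\tau_j]$. Split these intervals into a total of at most $Cn^5/\delta$ short ones.

Let $[s,s']\subseteq I_j$ be one of these and put $u:=\ell_{s'}-\ell_s$. Run the frozen walk at time $s$ from $x_j$, stopping it when it hits $\cD$ or leaves $B(x_j,D)\cap\{\ell_s\ge L_0\}$. With $T:=\lfloor D^2/\log^2n\rfloor$, we have three bounds.
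\begin{itemize}
\item By Lemma \ref{short}(b), each step changes the mean of $u$ by at most $2\delta^2$.
\item By Lemma \ref{frozen}, the walk leaves $B(x_j,D)\cap\{\ell_s\ge L_0\}$ within $T$ steps with probability at most $\delta$.
\item By \eqref{green} and \eqref{res1}, the mean number of visits to any site $y$ before stopping is at most $\pi_s(y)R_s(y,\Gamma_M)\le10n_0^6L^{12}$.
\end{itemize}
Averaging the mean of $u$ along the stopped walk over its first $T$ positions, we arrive at
\[
u(x_j)\le\frac{10n_0^6L^{12}}{T}\sum_{y\in B}u(y)+\sum_{y\in\cD\cap B}u(y)+Cn^2\delta^2 .
\]
Now sum over all the short intervals. Each site of $B$ gains less than $L^3$ in total, and $|B|\le CT\log^2n$. Hence
\[
\frac{D}{4n_0}L_0^2\le Cn_0^6L^{15}\log^2n+n_0^3L^3+Cn^7\delta\le L^{16} .
\]
The left side exceeds $L^{17}$, so \eqref{high} must hold.

\smallskip\noindent
{\bf Step V.} Suppose $|o|>2n$, so that $\Gamma_0=\Lambda^c$. By \eqref{sigma}, the two times in Definition \ref{regular} for the site $o$ are at most $\sigma$ whenever they are finite. Thus (R1) follows from \eqref{high}.

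For (R2), we work at the time when $o$ reaches level $L$. Let $\cC$ be the set of sites joined to $o$ within $B(o,n)$ by edges of conductance at least $L^\gamma n^{-3}$. Assume, for a contradiction, that $\ell<2L$ on $\cC$.

By part (a), the effective conductance between $o$ and $\Lambda^c$ is at least $L^{\gamma-5}$. Deleting the edges of conductance below $L^\gamma n^{-3}$ reduces it by at most their total conductance, which is at most $8L^\gamma/n\le\frac12L^{\gamma-5}$. Let $\theta$ be the unit current flow from $o$ to $\Lambda^c$ in the remaining network. It is supported on edges with both ends in $\cC$, and these have conductance at most $5(2L)^\gamma$. Therefore
\begin{equation}\label{energy}
\sum_e\theta(e)^2\le5(2L)^\gamma\cdot2L^{5-\gamma}\le L^6 .
\end{equation}

Call a connected component of $\{y\in\Lambda:\ell(y)\ge2L\}$ a \emph{ridge} if it contains a site of $B(o,n/3)$ of level at least $L^3$. Ridges are disjoint from $\cC$, and by \eqref{high} each site of $\cC\cap B(o,n/4)$ is within distance $2D$ of a ridge. We claim that every ridge $S$ has at least $nL^{50}$ sites.

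Suppose first that some site of $S\cap B(o,2n/3)$ has level at least $L^{400}$. By part (a), \eqref{path} and \eqref{pi}, it is joined to $\Lambda^c$ by a path on which $\ell\ge L^{200}$. By \eqref{spread}, $S$ then contains all sites of $\Lambda$ within distance $L^{66}$ of this path. There are at least $nL^{66}/4$ of those.

Suppose instead that $\ell<L^{400}$ on $S\cap B(o,2n/3)$. Start the frozen walk at a site of $S\cap B(o,n/3)$ of level at least $L^3$. By Lemma \ref{frozen} with $H=2L$, with probability at least $1/2$ it spends its first $n^2/(10\log^2n)$ steps in $S\cap B(o,2n/3)$. By part (a) and \eqref{green}, it makes on average at most $5L^{2000}$ visits to each site of this set before leaving $\Lambda$. Hence $|S|\ge n^2L^{-2001}\ge nL^{50}$, as claimed.

The number $k\ge1$ of ridges therefore satisfies
\begin{equation}\label{few}
k\le4nL^{-50} .
\end{equation}

We now use planarity to show that so few ridges leave too little room for the flow. The divergence of $\theta$ is an integer at each site of $\Lambda$. So there is a function $\psi$, defined on the unit squares with a corner in $\Lambda$ and taking values in $\R/\Z$, whose increment from the right to the left of each oriented edge $e$ meeting $\Lambda$ is $\theta(e)$ modulo one. Since $\theta$ vanishes on all edges that meet a ridge, $\psi$ is constant on the squares that touch any one ridge. Let $V\subset\R/\Z$ be the set of these constants. As $|V|\le k$, we have $\int_{\R/\Z}{\rm dist}(v,V)\,dv\ge1/(4k)$.

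Fix an integer $0\le r\le n/5$ and go once around the edges that leave $B(o,r)$. Each such edge $e$ moves $\psi$ along an arc of length $|\theta(e)|$. The total flow through these edges is one, so the arcs cover $\R/\Z$. If $\theta(e)\ne0$, then $e$ is within distance $2D$ of a ridge. Following a chain of squares to that ridge, we see that each point of the arc of $e$ is within $2\sum_{e'}|\theta(e')|$ of $V$, where $e'$ runs over the edges within distance $3D$ of $e$. Hence
\[
\frac1{4k}\le2\sum_{e\text{ leaving }B(o,r)}\ \sum_{e'}|\theta(e)|\,|\theta(e')| .
\]
Summing over $r$ and using \eqref{energy}, we obtain
\[
\frac nk\le CD^2\sum_e\theta(e)^2\le CL^{42} .
\]
This contradicts \eqref{few}, and so proves part (b).

\smallskip\noindent
{\bf Step VI.} Let $o=0$, and let $t$ be the first time at which either some site has level $L^3$ or $|X_t|=\lfloor n/2\rfloor$. This time is finite and at most $\sigma$. In view of \eqref{high}, in both cases some site has level $L^3$ at time $t$. By part (a) and \eqref{path}, that site is joined to $\Lambda^c\cup\{0\}$ by a path whose conductances exceed $5L^\gamma$. The walk has not yet left $B(0,n/2)$, so this path ends at the origin. Hence $\ell_t(0)\ge L$ by \eqref{pi}, which proves part (c). \qed

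\section{Proof of Theorem \ref{growthm}}\label{sec4}

We work on the event \eqref{as}. Let $t_r$ be the first time at which $|X_t|=r$, which is finite by Theorem \ref{recthm}. The next lemma shows that all sites of sufficiently high level gain local time at the same rate as the origin.

\begin{lem}\label{sync}
Fix $\ep>0$. For all large $r$, if $s\le t\le t_r$ and $\ell_s(x)\ge\lceil r^\ep\rceil$, then $u:=\ell_t-\ell_s$ satisfies $|u(x)-u(0)|\le1$.
\end{lem}

\begin{proof}
For an integer $L\ge r^\ep$, put $n:=L^{7pK}$ and $\delta:=n^{-20}$. We show that for all $s\le t\le t_r$,
\begin{equation}\label{syncL}
\ell_s(x)\ge L\quad\Rightarrow\quad|u(x)-u(0)|\le\delta^{2/3} .
\end{equation}
This is vacuous for $L>t_r$. So it suffices to deduce it from the same statement for $L^3$, in which the bound is $\delta^2$.

Fix a time in $[0,t_r]$, and consider at that time the sets
\[
U:=\{y\ne0:\sqrt L\le\ell(y)<L^3\},\qquad W:=\{0\}\cup\{y:\ell(y)\ge L^3\} .
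\]
We claim that each $y\in U$ is joined to $W$ by a path in $B(y,L^{pK})$ whose conductances are all at least $\pi(y)L^{-2pK}$.

Starting from $y$, as long as the current site $y'$ lies in $U$ and $|y'|>2L^{3p}$, apply (R2) to it at scale $\lfloor\ell(y')\rfloor$. This is permitted by \eqref{as}, since $|y'|\le r$. Each application multiplies the level by at least $3/2$, moves us by at most $L^{3p}$, and uses conductances of at least $\pi(y)L^{-10p}$. After $O(\log L)$ applications we reach either $W$, or a site $y'\in U$ with $\ell(y')\ge\ell(y)$ and $|y'|\le2L^{3p}$.

In the latter case $\ell(0)\le8L^{9p}$, by \eqref{sigma} for the box $B(0,2L^{3p})$. Apply Proposition \ref{step} with $o=0$ and the two scales $L_0:=\lfloor L^{1/(2K)}\rfloor$ and $L_0^{K^2}>8L^{9p}$. The corresponding box has radius $n'=L_0^{pK^2}\le L^{pK/2}$. By part (c), the walk has not left $B(0,n'/2)$. By \eqref{sigma}, part (a) and \eqref{path}, the site $y'$ is therefore joined to the origin within $B(0,n')$ by conductances of at least $\ell(y')^{\gamma-5}/(9n'^2)$. This proves the claim.

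Let $f$ be supported in $U$. By the Cauchy--Schwarz inequality along the path from $y$, the term $\pi(y)f(y)^2$ is at most $9L^{4pK}$ times the energy of $f$ in $B(y,L^{pK})$. Summing over $y$ gives
\[
\sum_y\pi(y)f(y)^2\le81L^{6pK}\cE(f,f) .
\]
So the kernel of the frozen walk killed outside $U$ has norm at most $1-L^{-6pK}/81$ in $L^2(\pi)$. Starting from any $x\in U$, this walk survives $n-1$ steps with probability at most $CnL^{2\gamma}\exp(-L^{pK}/C)\le\delta$. If also $\ell(x)\ge L$, we apply \eqref{sigma} and Lemma \ref{frozen} in the quiet box $B(x,n)$, with $H=\sqrt L$. We find that with probability at least $1-2\delta$, the frozen walk leaves $U$ within $n-1$ steps and does so by entering $W$.

Now let $x\ne0$ and $\ell_s(x)\ge L$. The part of $[s,t]$ after $x$ reaches level $L^3$ contributes at most $\delta^2$ to $|u(x)-u(0)|$. By \eqref{sigma}, the part before that time splits into at most $Cn^5/\delta$ intervals that are short for $B(x,n)$. Let $u'$ be the increment of $\ell$ over one of them, and take $U$ and $W$ at its start.

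By \eqref{syncL} for $L^3$, we have $|u'-u'(0)|\le\delta^2$ on $W$. Since $W$ meets $B(x,n)$, it follows that $u'(0)\le2\delta$. Stop the frozen walk from $x$ when it leaves $U$, or after $n-1$ steps. By Lemma \ref{short}(b), each step changes the mean of $u'$ by at most $2\delta^2$. Hence
\[
|u'(x)-u'(0)|\le2n\delta^2+\delta^2+4\delta^2\le3n\delta^2 .
\]
Summing over the short intervals gives $|u(x)-u(0)|\le Cn^6\delta+\delta^2\le\delta^{2/3}$, which is \eqref{syncL}.
\end{proof}

\medskip
\noindent\emph{Proof of Theorem \ref{growthm}.}
Fix a small $\ep>0$, take $r$ large, and put $L:=\lceil r^\ep\rceil$. Consider times up to $t_r$. When a site reaches level $5L$, each of its neighbors has level at least $L$, by Lemma \ref{levels}(c) for the box $B(0,r)$. From then on Lemma \ref{sync} applies to both sites. Consequently,
\begin{equation}\label{lip}
|\ell_{t_r}(x)-\ell_{t_r}(y)|\le6L\qquad\text{for all }x\sim y .
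\end{equation}
The site $X_{t_r}$ has level zero at time $t_r$, so all levels at that time are at most $24Lr$.

For a lower bound, let $r_j:=3jL^p$, and suppose that $j\ge2$ and $r_j\le r$. The site $X_{t_{r_j}}$ is $L$-regular. By (R1), some site that is unvisited at time $t_{r_{j-1}}$ has level at least $2L^2$ at time $t_{r_j}$. By Lemma \ref{sync}, the level of the origin increases by at least one between these two times. Thus $\ell_{t_r}(0)\ge r/(4L^p)$. By \eqref{lip}, all sites of $B(0,r/(96L^{p+1}))$ then have level at least $r/(8L^p)$.

Since $\ep$ is arbitrary, at time $t_r$ all levels are at most $r^{1+o(1)}$. They vanish outside $B(0,r)$, and they are at least $r^{1-o(1)}$ throughout a box of radius $r^{1-o(1)}$ about the origin. By Lemma \ref{levels}(a), by that time the walk has made $r^{\gamma+3+o(1)}$ steps and $r^{\gamma+1+o(1)}$ visits to the origin. Now $\gamma+3=1/\nu$, and the theorem follows by monotonicity between the times $t_r$ and $t_{r+1}$. \qed

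\end{document}
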